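\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{introthm}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{recoll}[thm]{Recollection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\DN}{\mathrm{DN}}
\newcommand{\DMgm}{\mathrm{DM}_{\mathrm{gm}}}
\newcommand{\mcal}{\mathcal{M}}
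\newcommand{\nscr}{\mathscr{N}}
\newcommand{\qscr}{\mathscr{Q}}
\newcommand{\bscr}{\mathscr{B}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spec}{Spec}

\title{The standard and Bloch--Beilinson conjectures (and the motivic t-structure) as vanishing statements for Nori motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that three conjectures on algebraic cycles in characteristic zero are equivalent to the vanishing of extension groups between Tate objects in abelian categories of Nori motives. The standard conjectures amount to the vanishing of $\Ext^{2n}(\Q,\Q(n))$ over $\C$ for $n\geqslant1$. Together with the Bloch--Beilinson conjecture, they amount to the vanishing, or merely the countability, of $\Ext^{2n-1}(\Q,\Q(n))$ for $n\geqslant2$. The existence of the motivic t-structure amounts to vanishing in degrees above $n$ over some explicit semi-local schemes. It also follows if the Nori realisation is full, or if it is faithful. The main step determines, one K-group at a time, when Nori motives compute rational K-theory.
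\end{abstract}

\tableofcontents

\section*{Introduction}

There are two candidates for the category of mixed motives in characteristic zero. Voevodsky's category computes Chow groups, but is not known to have a t-structure. Nori's category is abelian and has a good theory of weights, but its extension groups are not known to compute Chow groups. The main conjectures of the subject predict that the two agree. In this paper we show that Nori's category can detect by itself whether this is so: the conjectures are equivalent to the vanishing of certain extension groups between Tate objects, and these statements do not mention cycles.

\medskip
\textbf{Nori motivic cohomology.}
Building on \cite{IM,Tub}, Ruimy and Tubach \cite{RT} attach to every qcqs $\Q$-scheme $X$ of finite dimension abelian categories $\mcal(X,\Z)$ and $\mcal(X)=\mcal(X,\Q)$ of Nori motivic sheaves. Their bounded derived categories consist of modules over a single algebra $\nscr$ in \'etale motives, so that there is a realisation functor
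\[\rho\colon\DM(X,\Lambda)\to\DN(X,\Lambda)\]
from \'etale motives to Nori motives. They prove that $\rho$ is an equivalence if the motivic t-structure exists. We look for converses. Set
\[\EE^{i,n}(X):=\Ext^i_{\mcal(X)}(\Q,\Q(n)).\]
Thus $\EE^{i,n}(\C)$ is the group cohomology $\HH^i(\mathrm{G}_{\mathrm{mot}}(\C),\Q(n))$ of the motivic Galois group. It vanishes for $i>2n$ because of weights, and it should vanish for $i>n$. For $X$ smooth over a field, $\rho$ induces a \emph{cycle map} $\CH^p(X)_\Q\to\EE^{2p,p}(X)$.

\medskip
\textbf{Main results of this paper.}
The first degree that weights leave open accounts for the standard conjectures.

\begin{introthm}[Theorem \ref{thmA}]
The Lefschetz standard conjecture holds for all smooth projective complex varieties if and only if $\EE^{2n,n}(\C)=0$ for all $n\geqslant1$.
\end{introthm}

The next degree accounts for the conjectural filtration on Chow groups. By the Bloch--Beilinson conjecture we mean its weakest form, which only asks for a filtration and is equivalent to Murre's conjectures (Recollection \ref{BB}).

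\begin{introthm}[Theorem \ref{thmB}]
The following are equivalent.
\begin{enumerate}
\item $\EE^{2n-1,n}(\C)=0$ for all $n\geqslant2$.
\item $\EE^{2n-1,n}(\C)$ is countable for all $n\geqslant2$.
\item The cycle map is bijective for all smooth projective complex varieties.
\item The Lefschetz standard conjecture and the Bloch--Beilinson conjecture hold over $\C$.
\end{enumerate}
\end{introthm}

In particular, granting the standard conjectures, the mere existence of the filtration forces Beilinson's formula
\[\Gr^\nu_F\CH^p(X)_\Q\simeq\Ext^\nu_{\mcal(\C)}(\Q,\HH^{2p-\nu}(X)(p)),\]
and an integral version of it (Corollary \ref{integral}).

To reach the t-structure we use Nori motives over singular schemes. Let $S^m$ be the boundary of the algebraic simplex $\Delta^{m+1}_\C$, semi-localised at the vertices.

\begin{introthm}[Theorem \ref{thmC}]
The following are equivalent.
\begin{enumerate}
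\item $\EE^{i,n}(S^m)=0$ for all $i>n\geqslant1$ and all $m\geqslant 1$.
\item The functor $\rho\colon\DMgm(\C)\to\D^b(\mcal(\C))$ is full.
\item The functor $\rho\colon\DMgm(\C)\to\D^b(\mcal(\C))$ is faithful.
\item The functor $\rho\colon\DM(X,\Lambda)\to\DN(X,\Lambda)$ is an equivalence for all $X$ and $\Lambda$.
\item The motivic t-structure exists over all fields of characteristic zero.
\end{enumerate}
In the first condition, the bound $n$ may be replaced by any bound independent of $m$.
\end{introthm}

\medskip
\textbf{From cycles to extensions.}
The difficult direction is to prove that extension classes come from cycles. It is the content of the following result.

\begin{introthm}[Theorem \ref{ladder}]
Let $m\geqslant1$. The following are equivalent.
\begin{enumerate}
\item For all smooth projective complex $X$ and all $n$, the map $\CH^n(X,l)_\Q\to\EE^{2n-l,n}(X)$ is bijective for $l<m$ and surjective for $l=m$.
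\item Over $\C$, the Lefschetz standard conjecture holds, Chow--K\"unneth decompositions exist, and for $l<m$ the projectors $\pi^i$ with $i\geqslant2n-l$ kill the homologically trivial part of $\CH^n(X,l)_\Q$.
\end{enumerate}
\end{introthm}

Note that the second condition says nothing about $\CH^n(X,m)$. The proof has three steps. The universal property of Nori motives lets us efface a given class on the non-positive cohomology of a Voevodsky motive. The hypotheses let us modify this motive until its positive cohomology has weights too small to contribute. It follows that every class is, up to a cycle, a multiple of a homologically trivial cycle, and we conclude as in Nakayama's lemma.

\medskip
\textbf{Earlier work.}
The closest results are those of M.~Saito on mixed Hodge modules of geometric origin. He proved that the Hodge conjecture implies the surjectivity of the corresponding cycle map and studied its injectivity \cite{Sai92}. The passage from vanishing at generic points to statements on cycles is a coniveau argument. Versions of it in Deligne cohomology are due to Jannsen, to Barbieri-Viale and Srinivas, and to Saito (see \cite{Sai99} and its references), and Beilinson argues in the same spirit with Lawson homology in \cite{Bei}. Section \ref{sec:cofibre} adapts these ideas. In the Hodge setting one has to assume the Hodge conjecture, whereas for Nori motives we obtain equivalences with purely algebraic conjectures.

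Beilinson \cite{Bei} showed that the motivic t-structure implies the standard conjectures. Hanamura \cite{Han} built the t-structure from the standard conjectures, Murre's conjectures and a vanishing conjecture for all higher Chow groups. Theorem 4 is a version of this for finitely many K-groups, in which no t-structure is available. The use of semi-local simplices is taken from the proof by Suslin and Voevodsky \cite{SV} that the Bloch--Kato conjecture implies the Beilinson--Lichtenbaum conjecture.

\medskip
\textbf{What remains open.}
We do not prove that Voevodsky and Nori motives agree, nor any of the conjectures above. Our theorems are unconditional equivalences between statements that remain open. We also do not know whether the vanishing of $\EE^{i,n}(\C)$ for all $i>n$ is enough for the t-structure (Remark \ref{fields}).

\section*{Notations and conventions}

All schemes are qcqs, of finite dimension and of characteristic zero. Coefficients are rational unless indicated. We write $\DM(X,\Lambda)$ for \'etale motives, $\DMgm$ for geometric motives and $\un$ for the unit. Fullness and faithfulness refer to homotopy categories, and t-structures are indexed cohomologically.

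A \emph{geometric motive} or a \emph{Chow motive} is over $\C$, and $\mcal=\mcal(\C)$. Chow motives are the direct summands in $\DMgm(\C)$ of finite sums of objects $h(X)(n)[2n]$, where $h(X)$ is the cohomological motive of a smooth projective variety. For $M$ geometric, $\HH^i(M)$ denotes the Nori motive $\HH^i(\rho M)$ or its underlying vector space. A morphism $f$ is \emph{homologically trivial} if $\HH^*(f)=0$. A morphism $\rho M\to\rho M'$ is \emph{algebraic} if it is of the form $\rho(f)$.

\begin{center}
\begin{tabular}{lll}
Cofibre of the unit of the Nori algebra & $\qscr$ & Definition \ref{defQ}\\
Comparison conditions & $(\mathrm C_m)$ & Proposition \ref{Cm}\\
Conditions on cycles & $(\mathrm V_l)$, $(\mathrm H_m)$ & Definition \ref{Hm}\\
Semi-local spheres & $S^m$ & Construction \ref{spheres}
\end{tabular}
\end{center}

\section{Preliminaries.}

\subsection{Reminders on Nori motives}

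\begin{recoll}\label{RT}
By \cite[\S\S2.3, 3.1, 3.3, 4.3]{RT} there is a commutative algebra $\nscr_\Z$ in $\DM(\Spec\Q,\Z)$, with rationalisation $\nscr$, having the following properties.
\begin{enumerate}
\item The category $\DN(X,\Lambda)$ is that of modules over the pullback of $\nscr_\Z\otimes\Lambda$ to $X$. The functor $\rho=-\otimes\nscr_\Z$ is monoidal and commutes with pullbacks and pushforwards.
\item For $\Lambda=\Z$ or $\Q$, the geometric objects of $\DN(X,\Lambda)$ form the category $\D^b(\mcal(X,\Lambda))$, where $\mcal(X,\Lambda)$ is the heart of the ordinary t-structure. Over a subfield of $\C$ this heart is Nori's category.
\item The unit $\un\to\nscr_\Z$ is an equivalence modulo every nonzero integer.
\end{enumerate}
\end{recoll}

\begin{recoll}\label{nori}
We need three facts about $\mcal$.
\begin{enumerate}
\item It is a Tannakian category with an exact weight filtration. Its pure objects are semisimple and their direct sums form Andr\'e's category of motives (\cite{Ara}, \cite[\S10.2]{HMS}). If $P$ is a Chow motive then $\HH^w(P)$ is pure of weight $w$, and every pure object of weight $w$ is a summand of some $\HH^w(P)$. Under the Lefschetz standard conjecture motivated cycles are algebraic, so that every morphism $\un\to\HH^0(P)$ in $\mcal$ is then induced by a morphism $\un\to P$.
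\item It is a Serre quotient of the abelian category of finitely presented additive presheaves on $\DMgm(\C)$, and the presheaf represented by $M$ is sent to $\HH^0(M)$ (\cite{IM,Tub}; see also \cite[\S\S2.2, 5.2]{RT}).
\item Let $\bscr\in\DM(\C)$ represent Betti cohomology, so that $\Hom(M,\bscr[-j])=\HH^j(M)^\vee$ for $M$ geometric. The Betti realisation of $\bscr$, which is Ayoub's motivic Hopf algebra, has no cohomology in positive degrees \cite[Corollaire 2.105]{Ayo}.
\end{enumerate}
\end{recoll}

The next lemma is well known.

\begin{lem}\label{ext}
Let $V,W\in\mcal$ have weights $\leqslant a$ and $\geqslant b$ respectively. Then $\Ext^r(V,W)=0$ for $r>a-b$. In particular $\rho P\simeq\bigoplus_i\HH^i(P)[-i]$ for every Chow motive $P$.
\end{lem}
\begin{proof}
We use induction on $r$, the case $r=0$ being clear. We may assume that $W$ is pure of weight $b$. Let $I$ be its injective hull in $\mathrm{Ind}\,\mcal$. As $W\subset I$ is essential, the part of $I$ of weights $\leqslant b$ is pure, hence semisimple, hence equal to $W$. So $I/W$ has weights $>b$, and $\Ext^r(V,W)$ is a quotient of $\Ext^{r-1}(V,I/W)=0$. The obstructions to splitting $\rho P$ lie in the groups $\Ext^{j-i+1}(\HH^j(P),\HH^i(P))$, which vanish.
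\end{proof}

\begin{lem}\label{lift}
Let $M$ be a geometric motive and let $u\colon W\to\HH^0(M)$ be a morphism in $\mcal$. There is a morphism of geometric motives $g\colon N\to M$ such that $\HH^0(g)$ is the composite of an epimorphism $\HH^0(N)\to W$ with $u$.
\end{lem}
\begin{proof}
Every finitely presented presheaf is a quotient of a representable one, and subobjects in a Serre quotient lift to subobjects. By Recollection \ref{nori}(2) and the Yoneda lemma, it follows that $W$ is a quotient of some $\HH^0(M')$, and that every subobject of $\HH^0(M'\oplus M)$ is the image of $\HH^0(N)$ for some $N\to M'\oplus M$. Apply this to the graph of $\HH^0(M')\to W\to\HH^0(M)$.
\end{proof}

\subsection{Weights and conjectures on cycles}

\begin{recoll}\label{weights}
The category $\DMgm(\C)$ carries Bondarko's bounded weight structure, whose heart consists of the Chow motives \cite{Bon}. We normalise it so that $P[j]$ has weight $j$ when $P$ is a Chow motive. For each $a$, every geometric motive $M$ sits in a triangle $M'\to M\to M''$ with $M'$ of weights $\leqslant a$ and $M''$ of weights $>a$. There are no nonzero morphisms from weights $\leqslant a$ to weights $>a$. If $M$ has weights $\leqslant a$ (resp. $\geqslant a$), then $\HH^i(M)$ has weights $\leqslant i+a$ (resp. $\geqslant i+a$).

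For $T$ of weights $\leqslant0$ we choose a triangle
\[T_{<0}\to T\to P_T\]
with $T_{<0}$ of weights $<0$ and $P_T$ a Chow motive.
\end{recoll}

\begin{recoll}\label{BB}
The \emph{Bloch--Beilinson conjecture} asserts that, for all smooth projective complex varieties $X$, the K\"unneth projectors are algebraic and the groups $\CH^p(X)_\Q$ carry finite decreasing filtrations $F^\nu$ such that:
\begin{enumerate}
\item $F^0$ is the whole group and $F^1$ consists of the homologically trivial cycles;
\item $F^\mu\cdot F^\nu\subset F^{\mu+\nu}$, and $F^\nu$ is preserved by pullbacks and pushforwards;
\item the K\"unneth projector onto $\HH^i(X)$ acts on $\Gr^\nu_F\CH^p(X)_\Q$ as the identity if $i=2p-\nu$, and as zero otherwise.
\end{enumerate}
By \cite[Theorem 5.2]{Jan} it is equivalent to Murre's conjectures.
\end{recoll}

\section{The cofibre of the unit of the Nori algebra.}\label{sec:cofibre}

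\subsection{Reduction to the complex numbers}

\begin{defi}\label{defQ}
Let $\qscr$ be the cofibre of $\un\to\nscr_\Z$. By Recollection \ref{RT}(3) it is $\Q$-linear, so it is also the cofibre of the rational unit $\un\to\nscr$. For a motive $A$ over $\Spec\Q$ we denote its pullbacks by the same letter and set $A^{i,n}(X)=\Hom_{\DM(X)}(\un,A(n)[i])$. We write $\HH^{i,n}(X)$ for rational motivic cohomology.
\end{defi}

As $\nscr^{i,n}=\EE^{i,n}$, we have long exact sequences
\begin{equation}\label{les}
\HH^{i,n}(X)\to\EE^{i,n}(X)\to\qscr^{i,n}(X)\xrightarrow{\partial}\HH^{i+1,n}(X).
\end{equation}
There are compatible sequences with integral coefficients, \emph{with the same third term}. Likewise, for geometric motives $T$ and $M$ we have exact sequences
\begin{equation}\label{les2}
\Hom(T,M)\xrightarrow{\rho}\Hom(\rho T,\rho M)\to\Hom(T,M\otimes\qscr)\xrightarrow{\partial}\Hom(T,M[1])\xrightarrow{\rho}\cdots
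\end{equation}

We use two standard properties of a $\Q$-linear motive $A$ \cite{CD}. The first is continuity: $A^{i,n}$ takes cofiltered limits with affine transition maps to colimits. The second follows from localisation and purity. Let $X$ be smooth over a field. A class in $A^{i,n}(X)$ with supports in codimension $\geqslant c$ has \emph{generic components} in
\begin{equation}\label{coniveau}
\bigoplus_{x\in X^{(c)}}A^{i-2c,n-c}(\kappa(x)),
\end{equation}
and if these vanish then the class is supported in codimension $\geqslant c+1$.

\begin{lem}\label{inj}
Let $A$ be a $\Q$-linear motive over $\Spec\Q$. For every extension of fields $K\subset L$, the map $A^{i,n}(K)\to A^{i,n}(L)$ is injective. If $A^{i,n}(\C)=0$, then $A^{i,n}(K)=0$ for every field $K$.
\end{lem}
\begin{proof}
By continuity, a class that vanishes over $L$ vanishes on a nonempty smooth $K$-variety. It then vanishes at a closed point, hence over $K$ by transfer. For the second claim, use continuity and embed the finitely generated subfields of $K$ in $\C$.
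\end{proof}

\begin{lem}\label{Qfields}
Let $K$ be a field. Then $\qscr^{i,n}(K)=0$ if $n\leqslant0$ or $i>2n$, and $\qscr^{i,n}(K)\simeq\EE^{i,n}(K)$ if $i>n$.
\end{lem}
\begin{proof}
The last claim holds because $\HH^{i,n}(K)=0$ for $i>n$. For the others we may take $K=\C$. By Lemma \ref{ext}, $\EE^{i,n}(\C)$ vanishes unless $0\leqslant i\leqslant2n$. For $n\leqslant0$, both $\HH^{i,n}(\C)$ and $\EE^{i,n}(\C)$ therefore vanish unless $i=n=0$, and then both are $\Q$.
\end{proof}

\begin{prop}\label{Cm}
Let $m\geqslant0$. The following conditions are equivalent; we denote them by $(\mathrm C_m)$.
\begin{enumerate}
\item $\qscr^{i,n}(\C)=0$ whenever $i>2n-m$.
\item $\qscr^{i,n}(X)=0$ whenever $i>2n-m$ and $X$ is smooth over a field.
\item $\Hom(T,P\otimes\qscr[-l])=0$ for $T$ geometric of weights $\leqslant0$, $P$ a Chow motive and $l<m$.
\item For every Chow motive $P$, the map
\[\rho_l\colon\Hom(\un,P[-l])\to\Hom(\un,\rho P[-l])\]
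is surjective for $l<m$ and injective for $l<m-1$.
\end{enumerate}
Condition $(\mathrm C_0)$ holds.
\end{prop}
\begin{proof}
The first condition implies the second by Lemma \ref{inj} and \eqref{coniveau}. The second gives the third for $T=\un$, hence by duality for $T=P'[-j]$ with $P'$ a Chow motive and $j\geqslant0$, hence in general by d\'evissage. The third for $T=\un$ is equivalent to the fourth by \eqref{les2}, and it gives the first on taking $P=\Q(n)[2n]$. The last claim is in Lemma \ref{Qfields}.
\end{proof}

For $P=h(X)(n)[2n]$, the map $\rho_l$ is the map $\CH^n(X,l)_\Q\to\EE^{2n-l,n}(X)$ of the introduction.

\subsection{From vanishing to cycles}

\begin{prop}\label{countable}
Let $p\geqslant1$ and assume that $\EE^{2n-1,n}(\C)$ is countable for $2\leqslant n\leqslant p$. Then $\EE^{2n,n}(\C)=0$ for $1\leqslant n<p$, and the cycle map $\CH^p(X)_\Q\to\EE^{2p,p}(X)$ is injective for every smooth projective complex variety $X$.
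\end{prop}
\begin{proof}
Let $2\leqslant n\leqslant p$. There is a countable field $k\subset\C$ with $\EE^{2n-1,n}(k)=\EE^{2n-1,n}(\C)$. Every finitely generated extension of $k$ embeds in $\C$ over $k$. By Lemma \ref{inj} and continuity, $\EE^{2n-1,n}(k)\to\EE^{2n-1,n}(L)$ is therefore bijective for every extension $L$ of $k$. In particular:
\begin{equation}\label{constant}
\text{for }L\supset\C,\text{ every class in }\EE^{2n-1,n}(L)=\qscr^{2n-1,n}(L)\text{ comes from }\C.
\end{equation}
The residue at the origin $\EE^{2n-1,n}(\C(t))\to\EE^{2n-2,n-1}(\C)$ is surjective, a section being the product with the class of $t$. It kills the classes coming from $\C$. This proves the first claim.

For the second claim we must show that $\partial\colon\qscr^{2p-1,p}(X)\to\CH^p(X)_\Q$ is zero. Suppose first that $p=1$. Any class $u$ is defined on a model $X_k$ over a finitely generated field $k$, and $\partial u$ is the image of $u$ under the integral boundary map $\qscr^{1,1}(X_k)\to\Pic(X_k)$. The source of this map is a $\Q$-vector space and its target is finitely generated by the theorems of Mordell--Weil and N\'eron. So $\partial u=0$.

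In general, let $u\in\qscr^{2p-1,p}(X)$ be supported in codimension $\geqslant c$. We prove that $\partial u=0$ by descending induction on $c$. If $c\geqslant p$ then $u=0$ by \eqref{coniveau} and Lemma \ref{Qfields}. Otherwise set $n=p-c$ and consider the finitely many nonzero generic components $u_x\in\qscr^{2n-1,n}(\kappa(x))$. Let $f_x\colon Y_x\to X$ be a smooth projective resolution of the closure of $x$.

We claim that $u_x$ extends to a class $w_x\in\qscr^{2n-1,n}(Y_x)$ with $\partial w_x=0$. If $n\geqslant2$, then by \eqref{constant} we may take $w_x$ to come from $\Spec\C$, and $\CH^n(\Spec\C)=0$. If $n=1$, then $\qscr^{*,1}$ is unchanged by restriction to a dense open subset, by \eqref{coniveau} and Lemma \ref{Qfields}. So $w_x$ exists, and $\partial w_x=0$ by the case $p=1$.

The class $u-\sum_x(f_x)_*w_x$ is supported in codimension $\geqslant c+1$. It has the same image as $u$ under $\partial$, because $\partial$ comes from a morphism of motives and thus commutes with pushforwards. This completes the induction.
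\end{proof}

\begin{prop}\label{tocycles}
If $\rho_0$ is surjective for all Chow motives, the Lefschetz standard conjecture holds over $\C$. If it is bijective for all Chow motives, so does the Bloch--Beilinson conjecture.
\end{prop}
\begin{proof}
Let $P$ and $P'$ be Chow motives. By Lemma \ref{ext}, any graded morphism $\HH^*(P)\to\HH^*(P')$ in $\mcal$ is induced by a morphism $\rho P\to\rho P'$. The latter is algebraic if $\rho_0$ is surjective for $P^\vee\otimes P'$. This applies to the K\"unneth projectors and to the inverses of the hard Lefschetz isomorphisms.

If $\rho_0$ is bijective, let $F^\nu\Hom(\un,P)$ be the image of $\Hom(\un,\tau^{\leqslant-\nu}\rho P)$. This finite filtration is functorial in $P$, and it is compatible with tensor products because $\otimes$ is t-exact. As $\rho P$ is split, we have $\Gr^\nu_F=\Ext^\nu(\un,\HH^{-\nu}(P))$ functorially in $P$. Taking $P=h(X)(p)[2p]$ gives the three properties of Recollection \ref{BB}.
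\end{proof}

\section{Extension classes and algebraic cycles.}

\subsection{Effacing a class by a geometric motive}

We begin with a lemma that does not depend on any conjecture.

\begin{lem}\label{efface}
Let $M$ be a geometric motive, let $y\colon\rho M\to K$ be a morphism in $\D^b(\mcal)$ and let $v\in\HH^0(M)$ be a vector killed by $\HH^0(y)$. There is a morphism of geometric motives $g\colon N\to M$ such that $v$ lies in the image of $\HH^0(g)$ and $y\circ\rho(g)$ vanishes on $\tau^{\leqslant0}\rho N$.
\end{lem}
\begin{proof}
Call $g$ a \emph{cover} if $v$ lies in the image of $\HH^0(g)$. We may replace $M$ by the source of a cover and $v$ by a preimage. Suppose that $y$ vanishes on $\tau^{<j}\rho M$ for some $j\leqslant0$, as it does for $j\ll0$. It suffices to find a cover after which $y$ vanishes on $\tau^{\leqslant j}$. The restriction of $y$ to $\tau^{\leqslant j}\rho M$ factors through a morphism $y_j\colon\HH^j(M)[-j]\to K$, so we need a cover with $y_j\circ\HH^j(g)[-j]=0$.

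Assume that $j<0$. A basis of $\HH^j(M)^\vee$ defines a morphism $\lambda\colon M\to\bscr[-j]^{\oplus r}$. Its Betti realisation kills $v$, by Recollection \ref{nori}(3). The target is a filtered colimit of geometric motives, so $\lambda$ factors through a morphism of geometric motives $M\to M'$ that kills $v$. Its fibre $g\colon N\to M$ is a cover. We have $\lambda\circ g=0$, which means that $\HH^j(g)=0$.

Assume that $j=0$. Let $V\subset\HH^0(M)$ be the kernel of $\HH^0(y)$; it contains $v$. The restriction of $y_0$ to $V$ factors through $\tau^{<0}K$. Represent this factorisation by chain maps $V\leftarrow C\to\tau^{<0}K$, where $C$ is a resolution of $V$ placed in degrees $\leqslant0$. Then the epimorphism $C^0\to V$ kills it. Lemma \ref{lift}, applied to $C^0\to\HH^0(M)$, gives the required cover.
\end{proof}

The lemma gives no control on the positive cohomology of $N$. This is where the conjectures on cycles enter.

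\begin{defi}\label{Hm}
Let $l\geqslant0$. Condition $(\mathrm V_l)$ says that if $P$ is a Chow motive such that $P[-l]$ has no cohomology in negative degrees, then every homologically trivial morphism $\un\to P[-l]$ is zero.

Condition $(\mathrm H_0)$ is the Lefschetz standard conjecture over $\C$. For $m\geqslant1$, condition $(\mathrm H_m)$ requires $(\mathrm H_0)$, the conditions $(\mathrm V_l)$ for $0\leqslant l<m$, and the existence of Chow--K\"unneth decompositions: every Chow motive is a finite sum of Chow motives each having cohomology in a single degree.
\end{defi}

For $P=\Q(n)[2n]$, the conditions $(\mathrm V_l)$ are the Beilinson--Soul\'e vanishing conjecture for $\C$.

\begin{lem}\label{normal}
Assume $(\mathrm H_m)$ and $(\mathrm C_m)$. Every homologically trivial morphism of geometric motives $c_1\colon\un\to T_1$ factors through a homologically trivial morphism $c\colon\un\to T$, where $T$ is geometric of weights $\leqslant0$ and $\HH^i(T)$ has weights $\leqslant i-m$ for all $i\geqslant0$.
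\end{lem}
\begin{proof}
We prove by induction on $l\leqslant m$ that we can reach the bound $i-l$.

\underline{Step 1:} The case $l=0$. Choose triangles
\[T'\to T\to T_1,\qquad P_1\to T'\to T''\]
with $T$ of weights $\leqslant0$, $T'$ of weights $\geqslant0$, $P_1$ a Chow motive and $T''$ of weights $\geqslant1$. As $\Hom(\un,T'[1])=0$, the morphism $c_1$ lifts to $c\colon\un\to T$, and $\HH^0(c)$ lands in the image of $\HH^0(T')$. Now $\HH^0(T)$ has weights $\leqslant0$ and $\HH^0(T'')$ has weights $\geqslant1$, so this image is also that of $\HH^0(P_1)$. By semisimplicity $\HH^0(c)$ lifts to a morphism $\un\to\HH^0(P_1)$, which by $(\mathrm H_0)$ is induced by a morphism $\un\to P_1$. Subtracting the composite $\un\to P_1\to T$ from $c$ gives a homologically trivial lift of $c_1$.

\underline{Step 2:} From $l<m$ to $l+1$. For $i\geqslant0$ let $G^i$ be the quotient of $\HH^i(T)$ of weight $i-l$. The projection $\tau^{\leqslant i}\rho T\to G^i[-i]$ extends to $\rho T$. Indeed, the obstruction is controlled by the groups $\Ext^{j-i+1}(\HH^j(T),G^i)$ for $j>i$, which vanish by Lemma \ref{ext}.

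Next, $G^i$ is a summand of the cohomology of a Chow motive $P$ whose cohomology lies in the single degree $i-l$. By $(\mathrm H_0)$ and $(\mathrm V_0)$ applied to $P^\vee\otimes P$, the motive $P$ has the same endomorphisms as its cohomology, so this summand lifts. We thus get a Chow motive $P'$ and a morphism
\[\rho T\to\bigoplus_{i\geqslant0}G^i[-i]\simeq\rho P'[-l]\]
which induces the projections on cohomology. By $(\mathrm C_m)$ and \eqref{les2}, it comes from a morphism $\psi\colon T\to P'[-l]$. By $(\mathrm V_l)$ we have $\psi\circ c=0$, so $c$ lifts to the fibre of $\psi$. This fibre has weights $\leqslant0$ and its cohomology is the kernel of $\HH^*(\psi)$. Hence the lift is homologically trivial and the bound $i-l-1$ holds.
\end{proof}

\begin{prop}\label{key}
Assume $(\mathrm H_m)$ and $(\mathrm C_m)$. Let $q\colon M\to\un$ be a morphism of geometric motives, let $P$ be a Chow motive and let $y\colon\rho M\to\rho P[-m]$ be a morphism. Suppose that some $v\in\HH^0(M)$ satisfies $q(v)=1$ and $y(v)=0$. Then there is a triangle of geometric motives
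\[N\xrightarrow{q\circ g}\un\xrightarrow{c}T\]
in which $T$ has weights $\leqslant0$, $c$ is homologically trivial, and $g\colon N\to M$ satisfies $y\circ\rho(g)=0$.
\end{prop}
\begin{proof}
Let $g_1\colon N_1\to M$ be given by Lemma \ref{efface}. As $q\circ g_1$ is surjective on $\HH^0$, its cofibre $c_1\colon\un\to T_1$ is homologically trivial. Let $c\colon\un\to T$ be given by Lemma \ref{normal} and let $N$ be its fibre. The morphism $N\to\un$ lifts to $N_1$, and we let $g$ be the composite with $g_1$.

The morphism $y\circ\rho(g)$ vanishes on $\tau^{\leqslant0}\rho N$, so it factors through $\tau^{\geqslant1}\rho N$. For $j\geqslant1$, the motive $\HH^j(N)\simeq\HH^{j-1}(T)$ has weights $\leqslant j-1-m$, while $\HH^i(P[-m])$ is pure of weight $i-m$. By Lemma \ref{ext},
\[\Ext^{j-i}\big(\HH^j(N),\HH^i(P[-m])\big)=0\qquad\text{for all } j\geqslant1\text{ and all } i.\]
Hence there is no nonzero morphism from $\tau^{\geqslant1}\rho N$ to $\rho P[-m]$.
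\end{proof}

\subsection{The comparison theorem}

\begin{thm}\label{ladder}
For every $m\geqslant0$, condition $(\mathrm H_m)$ is equivalent to condition $(\mathrm C_{m+1})$.
\end{thm}
\begin{proof}
Assume $(\mathrm C_{m+1})$. Then $(\mathrm H_0)$ holds by Proposition \ref{tocycles}. If $m\geqslant1$, the functor $\rho$ is fully faithful on Chow motives, so the decompositions of Lemma \ref{ext} lift. A morphism from $\un$ to a complex placed in degrees $\geqslant0$ is determined by its effect on $\HH^0$, so $(\mathrm V_l)$ follows from the injectivity of $\rho_l$. This proves $(\mathrm H_m)$.

Conversely, assume $(\mathrm H_m)$. As $(\mathrm C_0)$ holds, we may assume $(\mathrm C_m)$ by induction. It remains to show that $\rho_{m-1}$ is injective and that $\rho_m$ is surjective. Let $T$ have weights $\leqslant0$ and let $P$ be a Chow motive. Condition $(\mathrm C_m)$ applied to $T_{<0}[1]$ gives $\Hom(T_{<0},P\otimes\qscr[-m])=0$. Therefore
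\begin{equation}\label{top}
\text{every morphism }T\to P\otimes\qscr[-m]\text{ factors through }T\to P_T.
\end{equation}

\underline{Step 1:} The map $\rho_{m-1}$ is injective. For $m=0$ its source is zero, so let $m\geqslant1$. Let $z\colon\un\to P[1-m]$ satisfy $\rho(z)=0$. We may assume that the cohomology of $P[1-m]$ lies in a single degree $-r$. We prove that $z=0$ by induction on $r$, for all $P$ at once. If $r\leqslant0$ this follows from $(\mathrm V_{m-1})$.

Let $r\geqslant1$ and form the triangle
\[P[-m]\xrightarrow{\iota}M\xrightarrow{q}\un\xrightarrow{z}P[1-m].\]
It splits after applying $\rho$. Let $y\colon\rho M\to\rho P[-m]$ be a retraction of $\rho(\iota)$, and let $v$ be the preimage of $1$ in the complementary summand. Proposition \ref{key} provides $N$, $T$, $g$ and $c$. Complete $g$ and the identity of $\un$ to a morphism of triangles. This gives $z'\colon T\to P[1-m]$ with $z=z'\circ c$ and $\iota\circ z'[-1]=g\circ\delta$, where $\delta\colon T[-1]\to N$ is the connecting morphism. Composing the second identity with $y$ shows that $\rho(z')=0$.

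By \eqref{les2} we can write $z'=\partial x$ with $x\colon T\to P\otimes\qscr[-m]$. By \eqref{top}, $x$ comes from a morphism $x_0$ defined on $P_T$. Set $z''=\partial x_0$ and let $f\colon\un\to P_T$ be the composite of $c$ with $T\to P_T$. Then
\[z=z''\circ f,\qquad\rho(z'')=0,\qquad\HH^*(f)=0.\]
Write $P_T=\bigoplus_aP_a$, where $P_a$ has cohomology in degree $a$ only. For $a\geqslant0$ the component $\un\to P_a$ of $f$ is zero by $(\mathrm V_0)$. For $a<0$, the restriction of $z''$ to $P_a$ corresponds to a morphism $\un\to(P_a^\vee\otimes P)[1-m]$ which is killed by $\rho$. Its target has cohomology in degree $-(r+a)$, and $r+a<r$, so it is zero by induction. Hence $z=0$.

\underline{Step 2:} For every $y\colon\un\to\rho P[-m]$ there are a Chow motive $P_1$, a homologically trivial morphism $f_1\colon\un\to P_1$ and a morphism $y_1\colon\rho P_1\to\rho P[-m]$ such that $y-y_1\circ\rho(f_1)$ is algebraic.

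We may assume that $\HH^0(y)=0$. For $m\geqslant1$ this is automatic by weights, and for $m=0$ we achieve it by subtracting an algebraic class, using $(\mathrm H_0)$. Proposition \ref{key} with $M=\un$ then shows that $y=y'\circ\rho(c)$, where $c\colon\un\to T$ is homologically trivial and $T$ has weights $\leqslant0$. By \eqref{top}, the image of $y'$ in $\Hom(T,P\otimes\qscr[-m])$ comes from a morphism $x_0$ defined on $P_1:=P_T$. The morphism $\partial x_0\colon P_1\to P[1-m]$ is killed by $\rho$, so it is zero by Step 1. Hence $x_0$ is the image of some $y_1\colon\rho P_1\to\rho P[-m]$. Let $f_1$ be the composite $\un\to T\to P_1$. Then $y$ and $y_1\circ\rho(f_1)$ have the same image in $\Hom(\un,P\otimes\qscr[-m])$, as required.

\underline{Step 3:} The map $\rho_m$ is surjective. View $y_1$ as a morphism $\un\to\rho(P_1^\vee\otimes P)[-m]$ and apply Step 2 again. After $s$ iterations we find that $y$ differs by an algebraic class from a composite
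\[\un\xrightarrow{\rho(f_s\otimes\cdots\otimes f_1)}\rho(P_s\otimes\cdots\otimes P_1)\xrightarrow{y_s}\rho P[-m]\]
with all the $f_i$ homologically trivial. Each $\rho(f_i)$ factors through $\tau^{\leqslant-1}\rho P_i$. The composite therefore factors through a complex in degrees $\leqslant-s$, hence through $\tau^{\leqslant-s}(\rho P[-m])$. This truncation is zero for $s$ large, so $y$ is algebraic.
\end{proof}

\subsection{The standard and Bloch--Beilinson conjectures}

\begin{thm}\label{thmA}
The following are equivalent.
\begin{enumerate}
\item $\EE^{2n,n}(\C)=0$ for all $n\geqslant1$.
\item The cycle map is surjective for all smooth varieties over all fields of characteristic zero.
\item The Lefschetz standard conjecture holds over $\C$.
\end{enumerate}
\end{thm}
\begin{proof}
By Lemma \ref{Qfields}, the first condition is $(\mathrm C_1)$. It implies the second by Proposition \ref{Cm} and \eqref{les}, and it is the special case $X=\Spec\C$ of the second. The third is $(\mathrm H_0)$, so we conclude by Theorem \ref{ladder}.
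\end{proof}

\begin{thm}\label{thmB}
The following are equivalent, and they are equivalent to $(\mathrm C_2)$.
\begin{enumerate}
\item $\EE^{2n-1,n}(\C)=0$ for all $n\geqslant2$.
\item $\EE^{2n-1,n}(\C)$ is countable for all $n\geqslant2$.
\item The cycle map is bijective for all smooth projective complex varieties.
\item The Lefschetz standard conjecture and the Bloch--Beilinson conjecture hold over $\C$.
\end{enumerate}
\end{thm}
\begin{proof}
Condition $(\mathrm C_2)$ implies (1) by Lemma \ref{Qfields}, and (1) implies (2). Proposition \ref{countable} and Theorem \ref{thmA} show that (2) implies (3). By Proposition \ref{tocycles}, (3) implies (4).

By Theorem \ref{ladder}, it remains to see that (4) implies $(\mathrm H_1)$. This is classical \cite{Jan}. Homologically trivial endomorphisms of a Chow motive form a nilpotent ideal, so the K\"unneth projectors lift to orthogonal idempotents. For $(\mathrm V_0)$, let $P$ be cut out of $h(X)(p)[2p]$ by an idempotent $e$, and suppose that $P$ has no cohomology in negative degrees. Then $e$ kills $\HH^{2p-\nu}(X)$, hence $\Gr_F^\nu\CH^p(X)_\Q$, for every $\nu\geqslant1$. So $e$ is nilpotent on $F^1$, hence zero on it.
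\end{proof}

\begin{cor}\label{integral}
Assume the Lefschetz standard conjecture and the Bloch--Beilinson conjecture over $\C$. Let $X$ be smooth over a field $k$ of characteristic zero.
\begin{enumerate}
\item The map from integral \'etale motivic cohomology
\[\Hom_{\DM(X,\Z)}(\Z,\Z(p)[i])\to\Ext^i_{\mcal(X,\Z)}(\Z,\Z(p))\]
is bijective for $i\geqslant2p$ and surjective for $i=2p-1$.
\item If $X$ is projective and $k\subset\C$, the induced filtration on Chow groups satisfies
\[\Gr^\nu_F\CH^p(X)_\Q\simeq\Ext^\nu_{\mcal(k)}(\Q,\HH^{2p-\nu}(X)(p)).\]
\item We have $\Ext^1_{\mcal(k,\Z)}(\Z,\Z(1))\simeq k^\times$.
\end{enumerate}
\end{cor}
\begin{proof}
By $(\mathrm C_2)$ we have $\qscr^{i,p}(X)=0$ for $i\geqslant2p-1$, so the integral form of \eqref{les} gives (1). Then (2) follows as in Proposition \ref{tocycles}, since Lemma \ref{ext} holds over $k$ with the same proof. In (3) the map from $k^\times$ is surjective by (1). To prove that it is injective we may assume, by continuity of geometric Nori motives \cite[\S3.2]{RT}, that $k$ is finitely generated. Its kernel is a quotient of the $\Q$-vector space $\qscr^{0,1}(k)$, and $k^\times$ has no nontrivial divisible subgroup.
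\end{proof}

\begin{rem}
Proposition \ref{countable} applies one codimension at a time. If the single group $\Ext^3_{\mcal}(\Q,\Q(2))$ is countable, then for every smooth projective complex $X$ the group $\CH^2(X)_\Q$ has a filtration with three steps, on whose graded pieces correspondences act through their cohomology classes. For surfaces, this is the behaviour predicted by Bloch, with no restriction on the geometric genus.
\end{rem}

\section{The motivic t-structure.}

\subsection{Semi-local spheres}

\begin{constr}\label{spheres}
Let $\hat\Delta^m$ be the semi-localisation of $\Spec\C[t_0,\dots,t_m]/(\sum t_i-1)$ at its vertices. These schemes form a cosimplicial scheme. We define $S^m\subset\hat\Delta^{m+1}$ by the equation $t_0\cdots t_{m+1}=0$. It is the union of the faces $\hat\Delta^I$ for $\emptyset\neq I\subsetneq\{0,\dots,m+1\}$. By descent for closed covers \cite[\S3.3]{CD}, every motive $A$ satisfies
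\begin{equation}\label{descent}
\RG(S^m,A)\simeq\lim_I\RG(\hat\Delta^I,A).
\end{equation}
\end{constr}

The following vanishing goes back to \cite{SV}. We derive it from Levine's description of the zeroth slice.

\begin{lem}\label{SV}
For $i>n\geqslant1$ and all $m$, we have $\HH^{i,n}(S^m)=0$.
\end{lem}
\begin{proof}
Set $A_j=\RG(\hat\Delta^j,\Q(n))$. The motivic cohomology of $\hat\Delta^j$ injects into that of its function field \cite[Theorem 11.1]{MVW}, so $A_j$ lies in $\D^{\leqslant n}(\Q)$. For an effective motive $A$, the geometric realisation of $\RG(\hat\Delta^\bullet,A)$ is the value on $\Spec\C$ of the zeroth slice of $A$ (\cite{Lev}, \cite[Theorem 2.2.6]{KL}). The zeroth slice of $\Q(n)$ vanishes for $n\geqslant1$, so $|A_\bullet|=0$.

The $j$-th graded piece of the skeletal filtration of $|A_\bullet|$ is a summand of $A_j[j]$. Hence $\mathrm{sk}_j|A_\bullet|[1]\simeq|A_\bullet|/\mathrm{sk}_j|A_\bullet|$ lies in $\D^{\leqslant n-j-1}$. On the other hand, $\mathrm{sk}_j|A_\bullet|$ is the colimit of the punctured cube formed by the faces of $\hat\Delta^j$ \cite[Lemma 1.2.4.17]{Lur}. Complete this cube by $0$. Its total fibre is its total cofibre shifted by $-j-1$, so by \eqref{descent} we get
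\[\mathrm{fib}\big(A_j\to\RG(S^{j-1},\Q(n))\big)\simeq\mathrm{sk}_j|A_\bullet|[-j]\in\D^{\leqslant n}(\Q).\]
The lemma follows on taking $j=m+1$.
\end{proof}

\begin{prop}\label{bounded}
Assume that for each $n\geqslant1$ there is an integer $b(n)$ such that $\EE^{i,n}(S^m)=0$ for all $i>b(n)$ and all $m\geqslant1$. Then $\qscr^{i,n}(\C)=0$ for all $i$ and $n$.
\end{prop}
\begin{proof}
We use induction on $n$, the case $n\leqslant0$ being Lemma \ref{Qfields}. By the induction hypothesis, Lemma \ref{inj} and \eqref{coniveau}, the functor $\RG(-,\qscr(n))$ inverts dense open immersions of smooth complex varieties. By homotopy invariance and continuity, the pullback from $B:=\RG(\Spec\C,\qscr(n))$ to $\RG(\hat\Delta^I,\qscr(n))$ is then an equivalence for every $I$.

The diagram in \eqref{descent} is thus constant, and it is indexed by the poset of faces of an $m$-sphere. Therefore
\[\RG(S^m,\qscr(n))\simeq B\oplus B[-m],\]
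and $\qscr^{i,n}(\C)$ is a summand of $\qscr^{i+m,n}(S^m)$. For $i+m>n$, the latter group is $\EE^{i+m,n}(S^m)$ by Lemma \ref{SV} and \eqref{les}. It vanishes for $m$ large.
\end{proof}

\subsection{Criteria for Voevodsky and Nori motives to agree}

We use the term motivic t-structure in the sense of \cite{Bei,RT}.

\begin{thm}\label{thmC}
The following are equivalent.
\begin{enumerate}
\item $\EE^{i,n}(S^m)=0$ for all $i>n\geqslant1$ and all $m\geqslant1$.
\item For each $n\geqslant1$ there is an integer $b(n)$ with $\EE^{i,n}(S^m)=0$ for all $i>b(n)$ and all $m\geqslant1$.
\item The functor $\rho\colon\DMgm(\C)\to\D^b(\mcal)$ is full.
\item The functor $\rho\colon\DMgm(\C)\to\D^b(\mcal)$ is faithful.
\item Condition $(\mathrm H_m)$ holds for all $m$.
\item The functor $\rho\colon\DM(X,\Lambda)\to\DN(X,\Lambda)$ is an equivalence for every scheme $X$ and every commutative ring $\Lambda$.
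\item The category $\DMgm(K)$ has a motivic t-structure for every field $K$ of characteristic zero.
\end{enumerate}
\end{thm}
\begin{proof}
The equivalence of (6) and (7) is proved in \cite{Tub} and \cite[\S\S3.4, 4.2]{RT}. Clearly (6) implies (3) and (4), and (1) implies (2).

Assume (3). The scheme $S^m$ is a cofiltered limit of affine schemes of finite type $a\colon U\to\Spec\C$. The motive $a_*\un$ is geometric and $\rho$ commutes with $a_*$. So $\HH^{i,n}(U)\to\EE^{i,n}(U)$ is surjective, and by continuity the same holds for $S^m$. Lemma \ref{SV} then gives (1).

Assume (4). Let $P$ be a Chow motive and let $z\colon\un\to P$ be a cycle that is not homologically trivial. By Lemma \ref{ext} and semisimplicity, $\rho(z)$ is a split monomorphism. Hence $\rho$ kills the morphism $\mathrm{fib}(z)\to\un$, which is therefore zero. So $z$ has a retraction and is not numerically trivial. Thus homological and numerical equivalence agree, which implies $(\mathrm H_0)$ by \cite[Theorem 4-1 and Proposition 5-1]{Kle}. By Theorem \ref{ladder}, $\rho$ is full on Chow motives, hence fully faithful on them. As in the first paragraph of the proof of that theorem, we get Chow--K\"unneth decompositions and all the conditions $(\mathrm V_l)$. This is (5).

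Finally, assume (2) or (5). By Proposition \ref{bounded} or Theorem \ref{ladder}, we have $\qscr^{i,n}(\C)=0$ for all $i$ and $n$. By Proposition \ref{Cm} the same holds on every smooth $\Q$-scheme, so $\qscr=0$. This means that $\un\to\nscr_\Z$ is an equivalence, and (6) follows from Recollection \ref{RT}(1).
\end{proof}

\begin{rem}\label{fields}
With finite coefficients, Suslin and Voevodsky only need a hypothesis over fields, because Gabber's rigidity theorem extends \'etale cohomology classes from a singular semi-local scheme to a smooth neighbourhood. We know of no substitute for this theorem in rational Nori motivic cohomology. This is why the schemes $S^m$ appear in Theorem \ref{thmC}, while $\Spec\C$ is enough for Theorems \ref{thmA} and \ref{thmB}.
\end{rem}

\end{document}
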